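# The Hopf invariant and weak approximation in fractional Sobolev spaces of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every continuous map from a closed manifold of dimension n ≥ 2 to a closed manifold is homotopic to a smooth map whose n-energy is bounded linearly by the nonlocal gap potential of the original map. Hence all the critical energies W^{s,n/s}, 0 < s ≤ 1, have comparable infima in every homotopy class. This gives the sharp estimate of the Hopf invariant for all s, answering questions of Van Schaftingen and of Park and Schikorra. The same construction shows that smooth maps need not be weakly dense in W^{s,p} when 0 < s < 1 and sp is an integer.

## 1. Introduction

Let M be a closed connected Riemannian manifold of dimension n ≥ 2, with distance d. Let N ⊂ ℝ^ν be a closed smooth submanifold. For f: M → N, 0 < s < 1 and ε > 0, put

$$E_{1,k}(f)=\int_M|Df|^k,\qquad E_{s,p}(f)=\iint\frac{|f(x)-f(y)|^p}{d(x,y)^{n+sp}},\qquad G_{\varepsilon,k}(f)=\iint_{|f(x)-f(y)|>\varepsilon}\frac{\varepsilon^k}{d(x,y)^{n+k}}.$$

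The last quantity is the *gap potential*. It ignores oscillations smaller than ε.

### Previously known results

**The degree.** For f: Sⁿ → Sⁿ, Bourgain, Brezis and Mironescu [BBM] proved that |deg f| ≤ C E_{s,n/s}(f) for every s. Bourgain, Brezis and Nguyen [BBN] replaced the energy by G_{ε,n}. Nguyen obtained the range ε < (2+2/(n+1))^{1/2} and the scaling as ε → 0 [N2, N3].

**The Hopf invariant.** Let n = 4ℓ−1 and f: Sⁿ → S^{2ℓ}. The estimate

$$|\deg_H f|\le C\,E_{s,n/s}(f)^{(n+1)/n}\tag{1}$$

is due to Rivière [R] for s = 1 (see [SV] for general ℓ). Van Schaftingen [V] asked for a fractional version. He proved that a bound on the gap potential leaves only finitely many homotopy classes, with a doubly exponential count. Schikorra and Van Schaftingen [SV] proved (1) for s ≥ 1−1/(4ℓ) by commutator estimates. They also showed that the analytic inequality behind their proof is false for s < 2ℓ/(2ℓ+1).

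**Rational homotopy invariants.** Let N be simply connected and let I: πₙ(N) → ℝ be a homomorphism. Building on Hardt and Rivière [HR], Park and Schikorra [PS, Theorem 1.1] found an integer L_I and a threshold s₀ < 1 such that, for Lipschitz f: Sⁿ → N,

$$|I(f)|\le C\,E_{s,n/s}(f)^{(n+L_I)/n}\qquad(s_0<s\le1).\tag{2}$$

They note that (1) is open for small s, and they ask whether one can take s₀ = 0 in (2).

**Weak approximation.** Let H_W^{s,p}(M,N) be the set of maps in W^{s,p}(M,N) that are a.e. limits of smooth N-valued maps with bounded E_{s,p}. Bethuel [B2] proved that H_W^{1,3}(M,S²) ≠ W^{1,3}(M,S²) when dim M ≥ 4. Detaille and Van Schaftingen [DV, Theorems 1.1 and 1.2] proved that

$$H_W^{1,k}(M,N)\ne W^{1,k}(M,N)\quad\text{whenever }\dim M>k\tag{3}$$

in two cases: for k = 4ℓ−1 and N = S^{2ℓ}, and for every integer k ≥ 2 with a suitable closed manifold N = 𝒩_k. Their extension to W^{s,p} requires s ≥ 1.

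### New results

Let N_ε be the union of the convex hulls of all subsets of N of Euclidean diameter at most ε. Call ε₀ > 0 *admissible* if there is a Lipschitz map Π: N_{ε₀} → N that is the identity on N. Every small ε₀ is admissible, by nearest point projection. We fix an admissible ε₀ and such a map Π.

**Theorem A.** *There is a constant C, depending only on M and Lip Π, with the following property. For 0 < ε ≤ ε₀, every continuous f: M → N is homotopic to a smooth map g with*

$$\int_M|Dg|^n\le C\,G_{\varepsilon,n}(f).$$

No assumption is made on the topology of N. The theorem fails for n = 1: by [V], infinitely many homotopy classes of loops can have bounded E_{s,1/s}.

**Corollary 1.** *In every homotopy class of maps M → N, the infima of E_{1,n}, of E_{s,n/s} (0 < s < 1) and of G_{ε,n} (0 < ε ≤ ε₀) are comparable. The constants do not depend on the class or on ε.*

**Corollary 2.** *Let n = 4ℓ−1 and let f: Sⁿ → S^{2ℓ} be continuous. For every s ∈ (0,1),*

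$$|\deg_H f|\le C_\ell\,\big((1-s)E_{s,n/s}(f)\big)^{(n+1)/n}.$$

*For 0 < ε ≤ ε₀ < (2+2/(2ℓ+1))^{1/2},*

$$|\deg_H f|\le C_{\ell,\varepsilon_0}\,G_{\varepsilon,n}(f)^{(n+1)/n}.$$

*The exponent is optimal in both estimates.*

**Corollary 3.** *Estimate (2) holds for every s ∈ (0,1].*

The second theorem covers exponents below the dimension. In it and in Corollary 4, M may also be compact with boundary, for instance a ball.

**Theorem B.** *Let 2 ≤ k ≤ n be an integer, 0 < ε ≤ ε₀, and u ∈ W^{1,k}(M,N). Suppose that continuous maps f_j: M → N converge to u a.e. and that Γ = sup_j G_{ε,k}(f_j) is finite. Then there are smooth maps g_j: M → N converging to u in L^k with*

$$\int_M|Dg_j|^k\le C\Big(\int_M|Du|^k+\Gamma\Big).$$

**Corollary 4.** *Let 0 < s < 1 and sp = k ∈ {2,…,n}. Then*

$$H_W^{s,p}(M,N)\cap W^{1,k}(M,N)=H_W^{1,k}(M,N).$$

*Consequently, if dim M > k, then H_W^{s,p}(M,N) ≠ W^{s,p}(M,N) for N = 𝒩_k, and also for N = S^{2ℓ} when k = 4ℓ−1.*

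For example, smooth maps are not weakly sequentially dense in W^{s,3/s}(B⁴,S²) for any s ∈ (0,1). To my knowledge, no counterexample on a ball was known with s < 1 and sp an integer. We do not address the converse question, whether weak density in W^{1,k} implies weak density in all of W^{s,p}.

### Method

The starting point is the treatment of discrete topological charge by Briani, Cicalese and Kreutz [BCK, Section 5]. For a lattice spin field, they bound the number of edges where interpolation is ambiguous by the energy. They then interpolate convexly and project to the sphere. This gives a continuum map with the same charge and controlled Dirichlet energy, to which continuum theorems apply.

We carry out this scheme on a lattice of positions and scales (Section 3). Counting bad positions and scales by a nonlocal energy goes back to [BBM, BBN, V]. The new difficulty is that the interpolant has a logarithmically large energy between widely separated bad scales. In Section 4 we show that this excess lies in disjoint annuli, whose number is linear in the number of bad sites, and we remove it by a homotopy.

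The count of annuli uses the farthest point ordering [Go], in the spirit of net-trees [HM]. Conformal stretching of necks appears in [V]. The generic skeleta and the shrinking in Section 6 follow [B1, HL].

## 2. Preliminaries and proofs of the corollaries

For a Lipschitz map g, we write |Dg|(x) for its pointwise Lipschitz constant. It equals the operator norm of the derivative a.e. Balls in M of radius t ≤ diam M have volume comparable to tⁿ. Hence a ball of radius Kt contains at most C(K) points at mutual distances at least t.

If sp = k, Fubini's theorem and Chebyshev's inequality give

$$E_{s,p}(f)=p\int_0^{\operatorname{diam}N}\varepsilon^{p-k-1}G_{\varepsilon,k}(f)\,d\varepsilon,\qquad G_{\varepsilon,k}(f)\le\varepsilon^{k-p}E_{s,p}(f).\tag{4}$$

For u ∈ W^{1,k}(M,N) with k > 1 we have the known bounds (cf. [N1])

$$G_{\varepsilon,k}(u)\le CE_{1,k}(u),\qquad E_{s,k/s}(u)\le C_sE_{1,k}(u),\qquad \iint_{d(x,y)<3R}\frac{|u(x)-u(y)|^k}{R^{n+k}}\le CE_{1,k}(u).\tag{5}$$

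Indeed, by [Ha] there is ξ ≥ 0 with ‖ξ‖_k ≤ C‖Du‖_k and |u(x)−u(y)| ≤ d(x,y)(ξ(x)+ξ(y)) a.e. This gives the third bound. For the first, assume by symmetry that ξ(x) ≥ ξ(y) and integrate in y over d(x,y) > ε/(2ξ(x)). The second follows from the first and (4).

**Proof of Corollary 1.** Let e(f) be the infimum of E_{1,n} over smooth maps homotopic to f, and let p = n/s. By Theorem A and (4),

$$C\,E_{s,p}(f)\ge e(f)\,p\int_0^{\varepsilon_0}\varepsilon^{p-n-1}d\varepsilon=\frac{\varepsilon_0^{p-n}}{1-s}\,e(f).\tag{6}$$

Theorem A and (6) bound the two nonlocal infima from below by a multiple of e(f). The upper bounds follow from (5). ∎

**Proof of Corollaries 2 and 3.** Let N = S^m ⊂ ℝ^{m+1}. By Carathéodory's theorem, each x ∈ N_ε is a convex combination Σλ_i y_i of m+2 unit vectors at mutual distances at most ε. Thus

$$|x|^2=1-\tfrac12\sum_{i,j}\lambda_i\lambda_j|y_i-y_j|^2\ge1-\frac{\varepsilon^2}{2}\cdot\frac{m+1}{m+2}.$$

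So every ε₀ < (2+2/(m+1))^{1/2} is admissible, with Π(x) = x/|x|.

The case s = 1 of (1) and homotopy invariance give |deg_H f| ≤ C e(f)^{(n+1)/n}. The two estimates of Corollary 2 now follow from (6) with ε₀ = 1 and from Theorem A. By [SV, Section 4], there are maps with Hopf invariant 2j² and Lipschitz constant O(j^{1/(2ℓ)}). Together with (5), this proves optimality.

Corollary 3 follows in the same way from (6) and the case s = 1 of (2). ∎

**Proof of Corollary 4.** The inclusion ⊃ follows from (5), and the inclusion ⊂ from (4) and Theorem B. By (5), W^{1,k}(M,N) ⊂ W^{s,p}(M,N). Hence any map witnessing (3) lies in W^{s,p} but not in H_W^{s,p}. ∎

## 3. A spin field on a lattice of scales

**Proposition 5.** *Let f: M → N be continuous, 2 ≤ k ≤ n, 0 < ε ≤ ε₀, Λ ≥ 1 and 0 < R ≤ diam M. There are a finite set 𝓑 ⊂ M × (0,R] and a Lipschitz map F₀: M → ℝ^ν, constant if R = diam M, such that*

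$$\sum_{(z,t)\in\mathcal B}t^{n-k}\le C\varepsilon^{-k}G_{\varepsilon,k}(f),\tag{7}$$

$$\int_M\big(|DF_0|^k+R^{-k}|F_0-f|^k\big)\le C\iint_{d(x,y)<3R}\frac{|f(x)-f(y)|^k}{R^{n+k}},\tag{8}$$

*and the following holds.*

*Let X ⊂ M be compact. Let P ⊂ X be a finite set that meets each of the balls B(z,2t), (z,t) ∈ 𝓑, that meets X. Put ρ = min{R, dist(·,P)/8}, with ρ = R if P is empty. Then there is a Lipschitz map W: X → N_ε such that:*

1. *Π∘W is homotopic to f|_X.*
2. *W = F₀ wherever ρ = R.*
3. *If x,y ∈ X and 0 < d(x,y) ≤ Λ min{ρ(x),ρ(y)}, then the segment [W(x),W(y)] lies in N_ε and*

$$|W(x)-W(y)|\le C\varepsilon\,\frac{d(x,y)}{\min\{\rho(x),\rho(y)\}}.$$

*The constant C depends only on M and Λ.*

**Proof.**

*Step 1: sites and bad edges.* For j ≥ 0 put t_j = 2^{−j}R. Choose a maximal set Z_j ⊂ M whose points are at mutual distances greater than t_j. A *site* of level j is a pair v = (z_v,t_v) with z_v ∈ Z_j and t_v = t_j. Let μ_v be normalized volume on B_v = B(z_v,t_v).

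Put K = 50Λ. Join distinct sites v,w by an edge if

$$d(z_v,z_w)+\max\{t_v,t_w\}\le K\min\{t_v,t_w\}.$$

Each site has at most Δ = Δ(M,Λ) neighbours.

Let Ω = {(x,y): |f(x)−f(y)| > ε}. Call an edge vw *bad* if (μ_v⊗μ_w)(Ω) > 1/(16Δ²), and *good* otherwise. Let 𝓑 be the set of endpoints of bad edges. It is finite because f is uniformly continuous.

If vw is bad, then B_v and B_w lie in B(z_v,Kt_v) and have volumes comparable to t_vⁿ. Therefore

$$t_v^{n-k}\le C\,t_v^{-n-k}\,\big|\Omega\cap B(z_v,Kt_v)^2\big|.$$

A given pair (x,y) lies in B(z_v,Kt_v)² for boundedly many v of each level, and only if t_v > d(x,y)/(2K). So the sum of t_v^{−n−k} over these v is at most C d(x,y)^{−n−k}. Summing over v ∈ 𝓑 gives (7).

*Step 2: choosing the spins.* Write Ω_x = {y: (x,y) ∈ Ω}. Enumerate the sites, and choose points y_v ∈ B_v successively so that:

- (a) μ_w(Ω_{y_v}) ≤ 1/(4Δ) for every good edge vw;
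- (b) y_v ∉ Ω_{y_w} for every good edge vw with w earlier than v;
- (c) ∫|f(y_v)−f(y)|^k dμ_v(y) ≤ 4∬|f(x)−f(y)|^k dμ_v(x) dμ_v(y).

Each of these conditions excludes a set of μ_v-measure at most 1/4. For (a) and (c) this is Markov's inequality. For (b) it follows from (a) at the earlier sites. So the choice is possible.

Put u_v = f(y_v) ∈ N. By (b),

$$|u_v-u_w|\le\varepsilon\quad\text{on every good edge }vw.\tag{9}$$

*Step 3: interpolation.* Let χ_v(x) = (2−d(x,z_v)/t_v)₊. On each level these functions have bounded overlap, and their sum is at least 1. Dividing by that sum gives a partition of unity (φ_v) on each level, with Lip φ_v ≤ C/t_v.

Let θ_j be the function on (0,R] that is affine on each interval [t_{i+1},t_i] and satisfies θ_j(t_i) = δ_{ij}. For v of level j put ψ_v(x,t) = φ_v(x)θ_j(t). Then Σψ_v = 1 and Lip ψ_v ≤ C/t_v. Define

$$F(x,t)=\sum_v\psi_v(x,t)\,u_v\quad(0<t\le R),\qquad F(x,0)=f(x),\qquad F_0=F(\cdot,R).$$

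Call v *active* at (x,t) if ψ_v(x,t) > 0. In that case

$$t/2<t_v<2t,\qquad d(x,z_v)<2t_v.\tag{10}$$

In particular d(x,y_v) < 6t, so F is continuous on M × [0,R]. If R = diam M, then Z₀ is a single point and F₀ is constant.

Since the φ_v of level 0 sum to 1,

$$R|DF_0|(x)+|F_0(x)-f(x)|\le C\sum|u_v-f(x)|,$$

where the sum runs over the boundedly many v of level 0 with d(x,z_v) ≤ 2R. Moreover,

$$|u_v-f(x)|^k\le2^k\int\big(|u_v-f(y)|^k+|f(y)-f(x)|^k\big)\,d\mu_v(y).$$

Integrating in x and using (c) gives (8).

We record one consequence of (10):

(∗) If t ≤ t′ ≤ 2Λt and d(x,y) ≤ Λt, then any two distinct sites that are active at (x,t) or at (y,t′) are joined by an edge.

Indeed, their scales lie in (t/2,4Λt). So d(z_v,z_w)+max{t_v,t_w} ≤ 21Λt ≤ K min{t_v,t_w}.

*Step 4: passing below the bad sites.* Let t_* be the least scale of a site in 𝓑, or R if 𝓑 is empty. On X define

$$h=\max\{\rho,t_*/8\},\qquad W(x)=F(x,h(x)).$$

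The function h is (1/8)-Lipschitz and takes values in [t_*/8,R]. Thus W is Lipschitz, and property 2 holds.

Suppose that v ∈ 𝓑 is active at (x,t), where x ∈ X. Then B(z_v,2t_v) contains x, so it contains a point of P. By (10), ρ(x) < t_v/2 < t and t_*/8 < t. Hence h(x) < t. In other words, no site of 𝓑 is active at (x,t) when 0 < t ≤ h(x).

By (∗) and (9), it follows that F(x,t) ∈ N_ε for 0 ≤ t ≤ h(x). The homotopy Π(F(x,λh(x))), 0 ≤ λ ≤ 1, proves property 1.

Now let x,y be as in property 3, with h(x) ≤ h(y). Then d(x,y) ≤ Λh(x) and h(y) ≤ 2Λh(x). By (∗) and (9), at most Δ+1 sites are active at (x,h(x)) or (y,h(y)), and their spins form a set of diameter at most ε. The convex hull of this set contains [W(x),W(y)]. If w is one of these sites, then

$$|W(x)-W(y)|=\Big|\sum_v\big(\psi_v(x,h(x))-\psi_v(y,h(y))\big)(u_v-u_w)\Big|\le C\varepsilon\frac{d(x,y)}{h(x)}.$$

Since h ≥ ρ, this proves property 3. ∎

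## 4. Removing the necks

Proposition 5 gives |DW| ≤ Cε/dist(·,P) near P. In dimension k, the k-th power of this bound is not integrable. The next result removes the divergence, with a constant that does not depend on the position of the points of P.

**Proposition 6.** *Let k ≥ 2. Let Σ be ℝ^k or a closed Riemannian k-manifold, and let b > 0. In the second case assume that b is at most one tenth of the injectivity radius. Let P ⊂ Σ be finite and nonempty, and put δ = dist(·,P) and U = {δ < b}.*

*Let W: Ū → N_{ε₀} be Lipschitz and let η > 0. Assume that whenever 0 < d(x,y) ≤ 4 min{δ(x),δ(y)},*

$$[W(x),W(y)]\subset N_{\varepsilon_0}\quad\text{and}\quad|W(x)-W(y)|\le\eta\,\frac{d(x,y)}{\min\{\delta(x),\delta(y)\}}.\tag{11}$$

*Then Π∘W is homotopic, relative to ∂U, to a Lipschitz map g with*

$$\int_U|Dg|^k\le C\eta^k\,\#P.$$

*The constant C depends only on Σ and Lip Π.*

The geometric part of the proof is the following lemma.

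**Lemma 7.** *In this setting there is a family 𝒜 of at most C#P pairwise disjoint annuli A = {α < d(·,q) < β}, with q ∈ P and 0 ≤ α < β ≤ b/4, such that δ ≥ d(·,q)/2 on each A and*

$$\int_{U\setminus\bigcup\mathcal A}\delta^{-k}\le C\,\#P.$$

**Proof.** Order P as q₁,q₂,… so that each q_l with l ≥ 2 is a point of P farthest from {q₁,…,q_{l−1}}. Let τ_l be the minimum of that distance and b, and put τ₁ = b. The sequence (τ_l) is nonincreasing, and:

- (F1) d(q_i,q_l) ≥ τ_l for i < l.
- (F2) If 0 < t ≤ b, every point of P is at distance less than t from some q_l with τ_l ≥ t.

For (F2), let m be the last index with τ_m ≥ t. Either q₁,…,q_m exhaust P, or every point of P is within τ_{m+1} < t of one of them.

Call (i,l) a *link* if i ≤ l and d(q_i,q_l) ≤ 4τ_l. The points q₁,…,q_l are at mutual distances at least τ_l. So each l is the second entry of at most C links, and there are at most C#P links in all. Put

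$$J_i=(0,\tau_i)\setminus\bigcup_{l:\,(i,l)\text{ is a link}}[\tau_l/4,\,4\tau_l].$$

Since (i,i) is a link, J_i ⊂ (0,τ_i/4). Let 𝒜 consist of the annuli {α < d(·,q_i) < β}, where (α,β) is a component of some J_i. Their number is at most the number of links.

*The lower bound on δ.* Suppose that t = d(x,q_i) ∈ J_i and δ(x) < t/2. By (F2) there is q_l with τ_l ≥ t/2 and d(x,q_l) < t. Then l ≠ i and d(q_i,q_l) < 2t < τ_i, so l > i by (F1). Hence

$$\tau_l\le d(q_i,q_l)<2t\le4\tau_l.$$

Thus (i,l) is a link and t ∈ [τ_l/4,4τ_l]. This contradicts t ∈ J_i.

*Disjointness.* Annuli with the same centre are disjoint. Suppose that x lies in annuli centred at q_i and q_l, with i < l. Then d(x,q_i) ≤ 2δ(x) ≤ 2d(x,q_l). So d(q_i,q_l) ≤ 3d(x,q_l) < 3τ_l/4, which contradicts (F1).

*The integral.* Let x ∈ U∖P lie in no annulus. By (F2) there is q_i with τ_i ≥ δ(x) and t := d(x,q_i) < 2δ(x). We have 0 < t < 2τ_i and t ∉ J_i. So t ∈ [τ_l/4,4τ_l] for some link (i,l), where we take l = i if t ≥ τ_i. It follows that d(x,q_l) ≤ 8τ_l and δ(x) ≥ τ_l/8. The integral is therefore at most

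$$\sum_l(8/\tau_l)^k\,\big|\bar B(q_l,8\tau_l)\big|\le C\,\#P.\qquad∎$$

**Proof of Proposition 6.**

*Step 1: making the map radial on the necks.* By (11), |DW| ≤ η/δ on U∖P. By Lemma 7, the energy of W outside the annuli is at most Cη^k#P.

This bound survives two adjustments. First, where α = 0, increase α slightly, so that the energy of the Lipschitz map W on B(q,α) is at most η^k. Second, discard all annuli with β ≤ 8α. Each of them carries energy at most Cη^k, because |DW| ≤ 2η/d(·,q) there.

Consider a remaining annulus A, with centre q, and fix a unit vector e ∈ T_qΣ. For x ∈ A put t = d(x,q) and x* = exp_q(te). The map x ↦ x* is 1-Lipschitz from A to A. We have d(x,x*) ≤ 2t and δ(x), δ(x*) ≥ t/2. So (11) gives

$$[W(x),W(x^*)]\subset N_{\varepsilon_0},\qquad|W(x)-W(x^*)|\le4\eta.$$

Let ζ equal 1 on [2α,β/2], vanish at α and β, and be affine on the two remaining intervals. Replace W on A by

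$$W'(x)=(1-\zeta(t))W(x)+\zeta(t)W(x^*).$$

Do this on every annulus, and put W′ = W elsewhere.

The straight homotopy from W to W′ stays in N_{ε₀}. Hence g₀ = Π∘W′ is a Lipschitz map homotopic to Π∘W relative to ∂U. On the collars α < t < 2α and β/2 < t < β we have |DW′| ≤ Cη/t. So each collar carries energy at most Cη^k. On the *core* 2α < t < β/2, the map g₀ depends only on t.

List the cores as

$$A_i=\{a_i<d(\cdot,c_i)<a_i'\},\qquad i=1,\dots,m,$$

with a₁′ ≤ … ≤ a_m′. Then a_i′ > 2a_i, m ≤ C#P, and

$$\int_{U\setminus\bigcup A_i}|Dg_0|^k\le C\eta^k\,\#P.\tag{12}$$

*Step 2: stretching one core.* Suppose that a Lipschitz map g has the form γ(d(·,c)) on a core {a < d(·,c) < a′}. For 0 < λ ≤ 1 put

$$\kappa=\frac{\log(a'/a)}{\log(a'/(\lambda a))}.$$

Let T_λ be the identity outside B(c,a′). Inside, let it fix the angular variable of geodesic polar coordinates and act on the radius by

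$$t\mapsto t/\lambda\quad(t\le\lambda a),\qquad t\mapsto a'(t/a')^\kappa\quad(\lambda a\le t\le a').$$

This is a continuous family of bi-Lipschitz homeomorphisms with T₁ = id.

By a change of variables, the energy of g∘T_λ on λa < t < a′ is at most

$$C\kappa^{k-1}\int_a^{a'}|\gamma'(t)|^kt^{k-1}\,dt.$$

This tends to 0 as λ → 0, since k ≥ 2. The Euclidean k-energy is invariant under dilations, and in normal coordinates the metric on B(c,a) is Euclidean up to a factor 1+O(a²). Therefore, as λ → 0,

$$\int_{B(c,a')}|D(g\circ T_\lambda)|^k\le(1+C_0a^2)\int_{B(c,a)}|Dg|^k+o(1).\tag{13}$$

Here C₀ depends only on Σ, and C₀ = 0 if Σ = ℝ^k.

*Step 3: stretching all cores.* Put O_i = B(c_i,a_i′), and let H_i be the closed ball with centre c_i and radius a_i. Thus A_i = O_i∖H_i.

Let i < l. The set A_l is connected and disjoint from A_i. Its diameter 2a_l′ exceeds that of H_i. Hence A_l ∩ O_i = ∅. Since O_i is connected, either O_i ⊂ H_l or O_i ∩ O_l = ∅. In the first case, comparing diameters gives a_l ≥ a_i′ > 2a_i.

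For 0 ≤ i ≤ m define

$$\omega_i(x)=\prod_{l>i,\ x\in H_l}(1+C_0a_l^2).$$

By the previous paragraph, ω_i is constant on O_i for i ≥ 1. Also, the radii of the successive balls H_l containing a given point at least double. Hence 1 ≤ ω₀ ≤ C.

Define g_i from g_{i−1} by applying Step 2 to A_i. This is possible because the earlier changes took place in O₁,…,O_{i−1}, which do not meet A_i. Put

$$S_i=\int_{U\setminus\bigcup_{l>i}A_l}\omega_i\,|Dg_i|^k.$$

Outside O_i, the integrands and domains in S_i and S_{i−1} agree. On H_i we have ω_{i−1} = (1+C₀a_i²)ω_i. So (13) gives S_i ≤ S_{i−1}+η^k if λ is chosen small enough. By (12),

$$\int_U|Dg_m|^k=S_m\le S_0+m\eta^k\le C\eta^k\,\#P.$$

Take g = g_m. ∎

## 5. Proof of Theorem A

Apply Proposition 5 with k = n, R = diam M, Λ = 32 and X = M. Let P be the set of points z with (z,t) ∈ 𝓑 for some t. By (7),

$$\varepsilon^n\,\#P\le C\,G_{\varepsilon,n}(f).$$

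If P is empty, then W = F₀ is constant. So f is homotopic to a constant map, and we are done.

Otherwise ρ = δ/8, where δ = dist(·,P). Property 3 gives (11) on all of M, with η = Cε. Apply Proposition 6 with Σ = M and b equal to one tenth of the injectivity radius. Extend the resulting map by Π∘W outside U, where |DW| ≤ Cε/b. We obtain a Lipschitz map g, homotopic to f, with

$$\int_M|Dg|^n\le C\varepsilon^n(\#P+1)\le 2C\varepsilon^n\,\#P\le C'\,G_{\varepsilon,n}(f).$$

Finally, mollify g and project to N. The resulting smooth maps converge to g uniformly and in W^{1,n}. So one of them is homotopic to f and satisfies the same bound with 2C′. ∎

## 6. Proof of Theorem B

Suppose first that M has a boundary. Give its double a smooth metric, and compose u and f_j with the folding map onto M. That map is Lipschitz, and bi-Lipschitz on each half, so all the energies grow by at most a constant factor. By restriction, both (5) and Theorem B for M follow from the closed case. We therefore assume that M is closed.

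Put 𝓔 = E_{1,k}(u)+Γ. We may assume that 𝓔 > 0. Fix r with 1/r ∈ ℕ. It suffices to construct a Lipschitz map g: M → N with

$$\int_M|Dg|^k\le C\mathcal E,\qquad\int_M|g-u|^k\le Cr^k\mathcal E,\tag{14}$$

where C does not depend on r. We can then smooth g as in Section 5 and let r → 0.

*Step 1: a random cubical grid.* Realize a smooth triangulation of M as a subcomplex of the standard simplex in some ℝ^J. Its image under x ↦ x/|x|_∞ is a union 𝒦 of n-dimensional faces of [0,1]^J. This gives a bi-Lipschitz homeomorphism Φ₀: 𝒦 → M.

Subdivide 𝒦 by the grid of mesh r, and let 𝒦^i be the i-skeleton. There are at most Cr^{−n} cells, and each lies in boundedly many others. Integrals over 𝒦^i are taken with respect to i-dimensional measure. For a k-cell σ, inspection of coordinates gives

$$|x-y|\ge\operatorname{dist}(x,\partial\sigma)\qquad(x\in\sigma,\ y\in\mathcal K^k\setminus\operatorname{int}\sigma).\tag{15}$$

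Embed M in a Euclidean space, and let π_M be the nearest point projection. Put Φ(x) = π_M(Φ₀(x)+a), where a is uniformly distributed in a small fixed ball centred at 0. Each Φ is an L-bi-Lipschitz homeomorphism from 𝒦 to M, where L ≥ 1 depends only on M. For each x, the law of Φ(x) is at most C times the volume measure. Consequently, if S ⊂ 𝒦 is covered by m sets of diameter at most t, then

$$\mathbb P\big(\Phi(S)\cap B(z,2t)\ne\emptyset\big)\le Cm\,t^n\quad\text{for all }z\in M.\tag{16}$$

*Step 2: choosing the parameters and the grid.* Take R ≤ diam M such that b := 8LR ≤ r/4. A further smallness condition on R, independent of j, is imposed below.

By dominated convergence and (5), we can choose f = f_j, with j large depending on R, so that

$$\int_M|f-u|^k\le r^k\mathcal E,\qquad\iint_{d(x,y)<3R}\frac{|f(x)-f(y)|^k}{R^{n+k}}\le C\mathcal E.$$

Apply Proposition 5 to f with Λ = 32L². The set 𝓑 and the map F₀ do not depend on Φ. Put

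$$\Theta=|DF_0|^k+R^{-k}|F_0-f|^k.$$

By (8), ∫_M Θ ≤ C𝓔.

Let 𝒞 be the union, over all k-cells σ, of the collars {x ∈ σ: dist(x,∂σ) ≤ b}. For t ≤ R, the skeleton 𝒦^k is covered by Cr^{k−n}t^{−k} sets of diameter at most t. The set 𝒞 is covered by C(R/r)r^{k−n}t^{−k} such sets.

Call B(z,2t) a *bad ball* if (z,t) ∈ 𝓑. By (7), (16) and Fubini's theorem:

- the expected number of bad balls meeting Φ(𝒦^k) is at most Cr^{k−n}ε^{−k}𝓔;
- the expected number of bad balls meeting Φ(𝒞) is at most C(R/r)r^{k−n}ε^{−k}𝓔;
- the expectation of Σ_{i=0}^n r^{n−i}∫_{𝒦^i}Θ∘Φ is at most C𝓔.

We require R to be so small that the second bound is at most 1/4. By Markov's inequality, we can fix Φ so that no bad ball meets Φ(𝒞) and the other two quantities are at most four times their bounds.

Let X = Φ(𝒦^k). Form P by choosing one point of X in each bad ball that meets X. Then

$$P\cap\Phi(\mathcal C)=\emptyset,\qquad r^{n-k}\varepsilon^k\,\#P\le C\mathcal E,\qquad\sum_{i=0}^n r^{n-i}\int_{\mathcal K^i}\Theta\circ\Phi\le C\mathcal E.\tag{17}$$

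Let W: X → N_ε be given by Proposition 5, and put V = F₀∘Φ. Note that |DV|^k ≤ L^k Θ∘Φ everywhere.

*Step 3: the map on the k-skeleton.* For a k-cell σ put

$$P_\sigma=\sigma\cap\Phi^{-1}(P),\qquad\delta_\sigma=\operatorname{dist}(\cdot,P_\sigma),\qquad U_\sigma=\{x\in\sigma:\delta_\sigma(x)<b\}.$$

By (17), the points of P_σ are at distance greater than b from ∂σ. So the closure of U_σ lies in the interior of σ. By (15), applied to the other k-cells, the points of Φ^{−1}(P) outside σ are at distance greater than b from σ. Since b = 8LR, it follows that

$$\rho(\Phi(x))\ge\frac{\min\{\delta_\sigma(x),b\}}{8L}\qquad(x\in\sigma).$$

By property 2, W∘Φ = V on σ∖U_σ. By property 3 and the choice of Λ, the map W∘Φ satisfies (11) on the closure of U_σ, with η = Cε.

Apply Proposition 6, with Σ = ℝ^k, in every cell for which P_σ is nonempty. We obtain a Lipschitz map w: 𝒦^k → N that is homotopic to f∘Φ on 𝒦^k and equals Π∘V outside the sets U_σ. By (17),

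$$r^{n-k}\int_{\mathcal K^k}|Dw|^k\le Cr^{n-k}\Big(\int_{\mathcal K^k}\Theta\circ\Phi+\varepsilon^k\,\#P\Big)\le C\mathcal E.$$

Since f∘Φ is continuous on all of 𝒦, the homotopy extension property shows that w has a continuous extension 𝒦 → N.

*Step 4: extension to the higher skeleta.* For i = k+1,…,n, we extend w to a Lipschitz map 𝒦^i → N that still has a continuous extension to 𝒦 and satisfies

$$r^{n-i}\int_{\mathcal K^i}|Dw|^k\le C\mathcal E.\tag{18}$$

Suppose that this has been done on 𝒦^{i−1}. Then w has a Lipschitz extension w̃: 𝒦 → N, with no control on its Lipschitz constant. To obtain it, approximate a continuous extension uniformly by Lipschitz ℝ^ν-valued maps equal to w on 𝒦^{i−1}, and project to N.

On each i-cell Q, identified with [−r/2,r/2]^i, put

$$w(x)=\tilde w\Big(\frac{x}{\max\{\lambda,\,2|x|_\infty/r\}}\Big),\qquad0<\lambda<1.$$

This map is homotopic to w̃ relative to ∂Q. So the new map on 𝒦^i again extends continuously to 𝒦. By scaling and integration over concentric cubes,

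$$\int_Q|Dw|^k\le\lambda^{i-k}\int_Q|D\tilde w|^k+Cr\Big(\int_0^1t^{i-1-k}\,dt\Big)\int_{\partial Q}|Dw|^k,$$

where the derivative on ∂Q is tangential. Since i > k, the integral in t is finite and the first term tends to 0 with λ. Taking λ small gives (18).

*Step 5: distance to u.* On 𝒦^{k−1} we have w = Π∘V. Since Π is Lipschitz and fixes N,

$$|w-V|^k\le C|V-f\circ\Phi|^k\le Cr^k\,\Theta\circ\Phi\quad\text{on }\mathcal K^{k-1}.$$

Put Y_i = r^{n−i}∫_{𝒦^i}|w−V|^k. By (17), Y_{k−1} ≤ Cr^k𝓔.

For a Lipschitz map φ on a cube Q of side r, integration along a coordinate direction gives

$$\int_Q|\varphi|^k\le Cr\int_{\partial Q}|\varphi|^k+Cr^k\int_Q|D\varphi|^k.$$

Apply this to φ = w−V on each i-cell, and use (17) and (18). We get Y_i ≤ C(Y_{i−1}+r^k𝓔) for k ≤ i ≤ n. Hence Y_n ≤ Cr^k𝓔.

Let g = w∘Φ^{−1}. Then ∫_M|Dg|^k ≤ C𝓔, and

$$\|g-u\|_k\le\|g-F_0\|_k+\|F_0-f\|_k+\|f-u\|_k\le Cr\,\mathcal E^{1/k}.$$

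This is (14). ∎

## References

[B1] F. Bethuel, *The approximation problem for Sobolev maps between two manifolds*, Acta Math. 167 (1991).

[B2] F. Bethuel, *A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces*, Invent. Math. 219 (2020); arXiv:1401.1649.

[BBM] J. Bourgain, H. Brezis, P. Mironescu, *Lifting, degree, and distributional Jacobian revisited*, Comm. Pure Appl. Math. 58 (2005).

[BBN] J. Bourgain, H. Brezis, H.-M. Nguyen, *A new estimate for the topological degree*, C. R. Math. Acad. Sci. Paris 340 (2005).

[BCK] L. Briani, M. Cicalese, L. Kreutz, *Energy concentration in a two-dimensional magnetic skyrmion model: variational analysis of lattice and continuum theories*, arXiv, March 2025.

[DV] A. Detaille, J. Van Schaftingen, *Analytical obstructions to the weak approximation of Sobolev mappings into manifolds*, arXiv:2412.12889.

[Go] T. F. Gonzalez, *Clustering to minimize the maximum intercluster distance*, Theoret. Comput. Sci. 38 (1985).

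[Ha] P. Hajłasz, *Sobolev spaces on an arbitrary metric space*, Potential Anal. 5 (1996).

[HL] F. Hang, F. Lin, *Topology of Sobolev mappings II*, Acta Math. 191 (2003).

[HM] S. Har-Peled, M. Mendel, *Fast construction of nets in low-dimensional metrics and their applications*, SIAM J. Comput. 35 (2006).

[HR] R. Hardt, T. Rivière, *Connecting rational homotopy type singularities*, Acta Math. 200 (2008).

[N1] H.-M. Nguyen, *Some new characterizations of Sobolev spaces*, J. Funct. Anal. 237 (2006).

[N2] H.-M. Nguyen, *Optimal constant in a new estimate for the degree*, J. Anal. Math. 101 (2007).

[N3] H.-M. Nguyen, *A refined estimate for the topological degree*, C. R. Math. Acad. Sci. Paris 355 (2017).

[PS] W. Park, A. Schikorra, *Quantitative estimates for fractional Sobolev mappings in rational homotopy groups*, arXiv:2207.04207.

[R] T. Rivière, *Minimizing fibrations and p-harmonic maps in homotopy classes from S³ into S²*, Comm. Anal. Geom. 6 (1998).

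[SV] A. Schikorra, J. Van Schaftingen, *An estimate of the Hopf degree of fractional Sobolev mappings*, Proc. Amer. Math. Soc. 148 (2020); arXiv:1904.12549.

[V] J. Van Schaftingen, *Estimates by gap potentials of free homotopy decompositions of critical Sobolev maps*, Adv. Nonlinear Anal. 9 (2020); arXiv:1811.01706.
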